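# Irreducible polynomials with many prescribed coefficients over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\varepsilon>0$ and a sufficiently large finite field $\mathbb F_q$ of characteristic $p$. We show that for all large $n$ one can prescribe any $(\frac12-\frac1{2p}-\varepsilon)n$ coefficients of an irreducible polynomial of degree $n$. The previous record was $(\frac14-\varepsilon)n$, and $\frac n2+1$ is impossible. One can also prescribe all coefficients outside any block of $\varepsilon n$ consecutive positions. We prove the prime number theorem in all intervals of length $X^\varepsilon$, and in progressions to all moduli up to $X^{p/(p+1)-\varepsilon}$, where $X=q^n$.

## 1. Introduction

How many coefficients of a monic irreducible polynomial of degree $n$ over $\mathbb F_q$ can be prescribed? Moisio [Mo] studies the case of the trace and the norm. For fixed $n$ and $q\to\infty$ much is known [BBR]. For fixed $q$ and $n\to\infty$, the best results I know are the following.

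* **Arbitrary positions.** Wan [Wa] treated one coefficient and Pollack [Po] treated $(1-\varepsilon)\sqrt n$. Ha [Ha] reached $(\frac14-\varepsilon)n$ for $q\ge q_0(\varepsilon)$.
* **Leading and trailing coefficients.** The Riemann hypothesis allows slightly fewer than $n/2$ in total [Hay, Co]. For $n-h$ leading coefficients, Sawin [S1] obtained an error term of about $(n+2)^{2n-h}q^{(h+h/p)/2}$. This is nontrivial only when $q$ exceeds a power of $n$.
* **Progressions.** Sawin [S2] proved level of distribution $1-\varepsilon$ for squarefree moduli and $q\ge q_0(\varepsilon)$. For arbitrary moduli, such as $T^k$, Bagshaw [Ba] extended [SS] to reach any level below $\frac12+\frac1{62}$. He needs $p$ odd and $q$ large in terms of $p$, which excludes prime fields.

Gou, Wang and Xu [GWX] have recently studied analogues of Landau's problems over a fixed field. I have seen only part of their paper, and it may overlap with the short-interval case of Theorem 3.

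### Results

Throughout, $q$ is a power of the prime $p$, and the constant term is never prescribed to be $0$.

**Theorem 1.** *For every $\varepsilon>0$ there is $N(\varepsilon)$ such that the following holds for $q,n\ge N(\varepsilon)$. Let $I\subset\{0,\dots,n-1\}$, and prescribe the coefficient of $T^i$ for each $i\in I$. Suppose that some interval $W\subset\{1,\dots,n-1\}$ satisfies*
$$|I\cap W|\le \frac{p-1}{2p}\,|W|-\varepsilon n .$$
*Then the number of monic irreducible polynomials of degree $n$ with these coefficients is*
$$\bigl(1+O_\varepsilon(1/q)\bigr)\,q^{\,n-|I|}/n .$$

Nothing is assumed about $I$ outside $W$. Two special cases follow at once.

**Corollary 2.** *For $q$ and $n$ large in terms of $\varepsilon$, one can prescribe*

*(a) any $(\frac12-\frac1{2p}-\varepsilon)n$ coefficients, and hence any $(\frac12-\varepsilon)n$ coefficients if $p$ is large in terms of $\varepsilon$;*

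*(b) all coefficients outside any given block of $\varepsilon n$ consecutive positions.*

**The constant $\frac12$ is optimal.** For $n$ even, prescribe the odd coefficients to be $0$ and the constant term to be $(-1)^{n/2}$. These are $\frac n2+1$ conditions, and they force $f=g(T^2)$. If $g$ is irreducible, its roots have norm $1$ and so are squares in $\mathbb F_{q^{n/2}}$. Hence $f$ is always reducible.

For the second theorem, let $\mathcal P_h$ be the space of polynomials of degree $<h$. Let $M$ be monic and $1\le h\le n-\deg M$. Define a divisor on $\mathbb P^1$ over $\overline{\mathbb F}=\overline{\mathbb F}_q$ by
$$\mathfrak m=\sum_y e_y[y]=(\text{zeros of }M)+(n-h+1-\deg M)[\infty].$$
Let $\omega$ be the number of points of $\mathfrak m$, and $\omega_p$ the number of those with $p\mid e_y$.

**Theorem 3.** *For every $q$, and every monic $a$ of degree $n$ coprime to $M$,*
$$\Bigl|\,n\cdot\#\{v\in\mathcal P_h: a+Mv\text{ irreducible}\}-\frac{q^{h+\deg M}}{\varphi(M)}\Bigr|\le 2^{14n}q^{(h+b+1)/2},$$
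*where*
$$b=\min\Bigl\{\frac hp+\omega,\ \frac{h+n}p,\ \frac{h+\omega_p}2\Bigr\}.$$

For fixed $q\ge q_0(\varepsilon)$, this is an asymptotic formula with a power saving in each of the following cases.

* $M=T^k$ and $h\ge\varepsilon n$, in every characteristic. This covers all short intervals of length $X^\varepsilon$, and any $(1-\varepsilon)n$ leading and trailing coefficients.
* $M$ is arbitrary, $\deg M\le(\frac p{p+1}-\varepsilon)n$ and $h=n-\deg M$. Here $\omega_p\le(\deg M)/p$.

If $p$ is large in terms of $\varepsilon$, the error is at most $q^{(h+1)/2+\varepsilon n}$ for every modulus.

The thresholds for $q$ are very large, and I have not optimized them. I do not know whether $\frac12$ can be reached for small $p$. For $p=2$, Corollary 2(a) only recovers Ha's constant.

### Method and notation

For monic $f$ of degree $n$, put
$$\lambda_j(f)=\sum_{g\mid f,\ \deg g=j}\mu(g),\qquad\text{so that}\qquad \Lambda(f)=-\sum_{j=1}^n j\lambda_j(f).\tag{1}$$
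We write $Q=q^r$. In sums over $\mathbb F_Q$, arithmetic functions are those of $\mathbb F_Q[T]$.

Section 2 shows that the sum of $\lambda_j$ over any affine subspace involves only $2^{O(n)}$ Frobenius eigenvalues, where general Betti number bounds give $n^{O(n)}$. This reduces a problem over a fixed field to the limit $Q\to\infty$, with arbitrary implied constants. The proof is an equivariant version of the $p$-adic total degree method of Bombieri [Bo] and Adolphson–Sperber [AS].

Sections 3 and 4 bound the size of the eigenvalues. The use of vanishing cycles follows Katz [Ho, Appendix] and Sawin [S1]. Local product structure at the boundary comes from the squarefree case [S2], and logarithmic derivatives are used similarly in [S1].

For arbitrary positions the relevant varieties can be singular in small codimension. Section 5 handles this by enlarging the subspace in random directions.

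## 2. The number of Frobenius eigenvalues

Say that a sequence $(x_r)_{r\ge1}$ has *length at most $B$* if $x_r=\sum_\alpha m_\alpha\alpha^r$, with distinct $\alpha\in\mathbb C^\times$, integers $m_\alpha$, and $\sum|m_\alpha|\le B$. Length is subadditive and submultiplicative. Considering the poles of $\sum x_rt^r$ shows:
$$\text{if the length is at most }B\text{ and }x_r=O(q^{rw}),\text{ then }|x_1|\le Bq^w.\tag{2}$$

**Proposition 4.** *Let $L$ be an affine subspace, defined over $\mathbb F_q$, of the monic polynomials of degree $n\ge1$. For $0\le j\le n$, the sequence $N_r=\sum_{f\in L(\mathbb F_Q)}\lambda_j(f)$ has length at most $2^{9n}$.*

**Proof.** *Step 1: passing to the roots.* Let $d=\dim L$ and $m=n-d$. The variety
$$X=\Bigl\{x\in\mathbb A^n:\prod_i(T-x_i)\in L\Bigr\}$$
has dimension $d$. It is defined by symmetric polynomials $P_1,\dots,P_m$ of degree at most $1$ in each variable.

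Let $\Gamma=S_j\times S_{n-j}$, and let $\chi$ be the sign character of the first factor. Then
$$N_r=\frac{(-1)^j}{|\Gamma|}\sum_{\sigma\in\Gamma}\chi(\sigma)\,\#\{x\in X(\overline{\mathbb F}):x_i^Q=x_{\sigma(i)}\text{ for all }i\}.\tag{3}$$
To see this, group the points by $g=\prod_{i\le j}(T-x_i)$ and its cofactor, both of which lie in $\mathbb F_Q[T]$. For each ordering of their roots, the admissible $\sigma$ form a coset of the stabilizer. The total contribution is $0$ if $g$ has a repeated root. Otherwise it is $(-1)^j$ times the sign of Frobenius on the roots of $g$, which is $\mu(g)$.

Thus $(-1)^jN_r$ is the alternating trace of Frobenius on $H_c^*(X_{\overline{\mathbb F}},\mathbb Q_\ell)^\chi$. By Deligne [De], $N_r=\sum m_\alpha\alpha^r$, where each $\alpha$ is a $q$-Weil number of some weight $w\le2d$. Since $N_r\in\mathbb Z$, the conjugates $\alpha$ and $q^w/\alpha$ have the same multiplicity.

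Fix an embedding $\overline{\mathbb Q}\subset\mathbb C_p$, and normalize $\operatorname{ord}_q q=1$. One of $\alpha$ and $q^w/\alpha$ has $\operatorname{ord}_q\le d$. Hence
$$\sum_\alpha|m_\alpha|\le2\sum_{\operatorname{ord}_q\alpha\le d}|m_\alpha|.\tag{4}$$

*Step 2: Dwork's operator.* Write $q=p^\nu$. Let $\tau$ be the Frobenius automorphism of $\mathbb Q_q(\zeta_p)$ over $\mathbb Q_p(\zeta_p)$, and let $\gamma$ be a uniformizer of $\mathbb Q_p(\zeta_p)$. We use Dwork's splitting function [Dw], a series $\vartheta(t)=\sum\vartheta_it^i$ over $\mathbb Q_p(\zeta_p)$ with two properties:

* $\operatorname{ord}_p\vartheta_i\ge i/(p-1)$;
* $\prod_{i<s}\vartheta(\hat x^{p^i})=\zeta_p^{\operatorname{Tr}x}$ for $x\in\mathbb F_{p^s}$, where $\hat x$ is the Teichmüller lift.

Put $N=n+m$, $z=(x,y)$, and $H(z)=\sum_{i=1}^m y_iP_i(x)=\sum_u c_uz^u$. For $u\in\mathbb Z_{\ge0}^N$, let $w(u)$ be the total degree of $z^u$ in the $y$ variables. Let $\mathcal C$ be the set of $u$ such that each $x_i$ has exponent at most $w(u)$ in $z^u$.

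All exponents of $H$ lie in $\mathcal C$ and have $w=1$. So the $\Gamma$-invariant series $F=\prod_u\vartheta(\hat c_uz^u)$ has the form $\sum_{u\in\mathcal C}F_uz^u$, with $\operatorname{ord}_pF_u\ge w(u)/(p-1)$.

Let $\Omega^i$ be the Banach space over $\mathbb Q_q(\zeta_p)$ with orthonormal basis
$$\gamma^{w(u)}z^u\mathbf e_J\qquad(u\in\mathcal C,\ J\subset\operatorname{supp}u,\ |J|=i),$$
where $\mathbf e_J=\bigwedge_{k\in J}\mathbf e_k$. The group $\Gamma$ permutes this basis up to sign.

Let $U_p$ send $z^u$ to $z^{u/p}$ if $p\mid u$, and to $0$ otherwise. The semilinear operator $\Phi_1=\tau^{-1}\circ U_p\circ F$, acting trivially on $\mathbf e_J$, preserves $\Omega^i$ and commutes with $\Gamma$. Its matrix entry in row $u$ and column $v$ is $\tau^{-1}(F_{pu-v})\gamma^{w(v)-w(u)}$. Therefore
$$\text{every entry in row }u\text{ has }\operatorname{ord}_p\ge w(u).\tag{5}$$
So $\Phi=\Phi_1^\nu$ is linear and completely continuous. We have $\Phi^r=U_p^{\nu r}\circ F^{(r)}$, where $F^{(r)}(z)=\prod_{i<\nu r}F^{\tau^i}(z^{p^i})$.

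*Step 3: a twisted trace formula.* For $\sigma\in\Gamma$, let $Z_\sigma$ be the set of $z\in\overline{\mathbb F}^N$ with $z_i^Q=z_{\sigma(i)}$ for all $i$. At such a point the $Q$-th power map sends the term $c_uz^u$ to $c_{\sigma u}z^{\sigma u}$. Grouping the terms into $\sigma$-orbits gives $F^{(r)}(\hat z)=\zeta_p^{\operatorname{Tr}H(z)}$, with the trace taken from $\mathbb F_Q$.

On a cycle $c$ of $\sigma$, the nonzero solutions form a group of order $Q^{|c|}-1$, with character group $\mathbb Z^c/(Q-\sigma)\mathbb Z^c$. So for $v\in\mathcal C$, the sum $\sum_{z\in Z_\sigma}\hat z^v$ vanishes unless $v=Qu-\sigma u$ with $u$ integral. In that case $u=\sum_{k\ge0}Q^{-k-1}\sigma^kv$ lies in $\mathcal C$, and on each cycle $u$ is either zero or everywhere positive. Hence
$$\begin{aligned}\sum_{z\in Z_\sigma}\zeta_p^{\operatorname{Tr}H(z)}&=\sum_{u\in\mathcal C}F^{(r)}_{Qu-\sigma u}\prod_c\bigl(Q^{|c|}-1_{c\subset\operatorname{supp}u}\bigr)\\&=\sum_i(-1)^iQ^{N-i}\operatorname{Tr}(\Phi^r\sigma\mid\Omega^i).\end{aligned}$$
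The last equality follows by expanding the product, since $(-1)^{|c|}\operatorname{sgn}(c)=-1$.

Summing over $y$ shows that the left side is $Q^m$ times the count in (3). Averaging against $\chi$ gives
$$(-1)^jQ^mN_r=\sum_i(-1)^iQ^{N-i}\operatorname{Tr}\bigl(\Phi^r\mid(\Omega^i)^\chi\bigr).\tag{6}$$

*Step 4: counting.* The space $\Omega^\chi=\bigoplus_i(\Omega^i)^\chi$ has an orthonormal basis of signed orbit sums, with at most one for each orbit. The bound (5) still holds in this basis.

Every orbit contains an element whose $x$-exponents are sorted within each of the two blocks. So the number of basis vectors with $w\le n$ is at most
$$\binom{n+j}{j}\binom{2n-j}{n-j}\cdot\binom{n+m}{m}\cdot2^{N}\le2^{7n}.$$
This sorting is what replaces $n^{O(n)}$ by $2^{O(n)}$.

List the weights of the basis vectors as $w_1\le w_2\le\cdots$. By (5), $\bigwedge^s\Phi_1$ has norm at most $p^{-(w_1+\dots+w_s)}$. Hence $\bigwedge^s\Phi$ has norm at most $q^{-(w_1+\dots+w_s)}$. The same bound holds for its trace, which is up to sign the coefficient of $t^s$ in the Fredholm determinant $\det(1-t\Phi\mid\Omega^\chi)$ [Se].

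Suppose exactly $s$ eigenvalues of $\Phi$, counted with multiplicity, have $\operatorname{ord}_q\le n$. The Newton polygon gives $w_1+\dots+w_s\le ns$. Thus
$$s\le\sum_{i\le s}(n+1-w_i)\le(n+1)2^{7n}.$$

Exponentiating (6) gives an identity of $p$-adic meromorphic functions. Comparing zeros and poles, $q^m\alpha=q^{N-i}\beta$ for at least $|m_\alpha|$ pairs $(i,\beta)$, where $\beta$ runs with multiplicity over the eigenvalues on $(\Omega^i)^\chi$. If $\operatorname{ord}_q\alpha\le d$, then $\operatorname{ord}_q\beta\le n$. By (4), the length is at most $2(n+1)2^{7n}\le2^{9n}$. ∎

## 3. The size of the eigenvalues

Keep $n,M,h,a,\mathfrak m$ as in Theorem 3. View $v\in\mathcal P_h$ as a section of $\mathcal O(h-1)$, so that $\operatorname{ord}_\infty v=h-1-\deg v$. View $M$ as a section of $\mathcal O(n-h+1)$ with divisor $\mathfrak m$. Then $a$ is a section of $\mathcal O(n)$ that does not vanish on $\mathfrak m$.

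For $v\ne0$ over $\overline{\mathbb F}$, put $\phi=Mv/a$. At $y\in\mathfrak m$, with local parameter $z$ and $\phi'=d\phi/dz$, put
$$E_y=\min\{e_y,\ \operatorname{ord}_y(z\phi'/\phi)\}.$$
Thus $E_y>0$ exactly when $p\mid e_y+\operatorname{ord}_yv$. Define the divisor
$$G(v)=\sum_{y\in\mathfrak m}(\operatorname{ord}_yv+E_y)[y]+\sum_{y\notin\mathfrak m}\max(\operatorname{ord}_yv-1,0)[y].$$

Let $V\subset\mathcal P_h$ be a subspace of dimension $d\ge1$, defined over $\mathbb F_q$. Call a nonzero $v\in V_{\overline{\mathbb F}}$ *bad for $V$* if the restriction map $V_{\overline{\mathbb F}}\to H^0(G(v),\mathcal O(h-1))$ is not surjective. The bad vectors form a constructible cone.

Let $\bar\lambda_j$ be the mean of $\lambda_j$ over the monic polynomials of degree $n$ coprime to $M$.

**Proposition 5.** *Suppose the bad cone has dimension at most $b$, where $b\ge0$. Then, for $0\le j\le n$,*
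$$\Bigl|\sum_{v\in V}\lambda_j(a+Mv)-q^d\bar\lambda_j\Bigr|\le2^{12n}q^{(d+b+1)/2}.$$
*Moreover, $\bar\lambda_j=O_n(q^{1-j})$.*

**Proof.** We may take $b$ to be an integer. We let $(a,V)$ vary. Let $S$ be the space of tuples $s=(a,v_1,\dots,v_d)$, where $a$ is monic of degree $n$ and coprime to $M$, and the $v_i\in\mathcal P_h$ are linearly independent. It is open in an affine space. Our data give a point $s_0\in S(\mathbb F_q)$.

Write $v_c=\sum c_iv_i$, and define
$$\overline{\mathcal X}=\Bigl\{(s,[t:c],x)\in S\times\mathbb P^d\times(\mathbb P^1)^n:\operatorname{div}(ta+Mv_c)=\sum_i[x_i]\Bigr\},$$
as a fibre product over $\operatorname{Sym}^n\mathbb P^1$. It is finite and flat over $S\times\mathbb P^d$. Let $\iota:\mathcal X\hookrightarrow\overline{\mathcal X}$ be the open set $t\neq0$, and $\pi:\mathcal X\to S$ the projection. The fibres of $\pi$ are the varieties $X$ of Section 2.

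Work over $\overline{\mathbb F}$. Call a point of $\overline{\mathcal X}$ a *product point* if it lies in the image of a smooth morphism $\mathcal U\to\overline{\mathcal X}$ with the following property. There are a finite type scheme $Y$, an open $Y^\circ\subset Y$, and a smooth $S$-morphism $\mathcal U\to S\times Y$, such that $\mathcal X$ and $S\times Y^\circ$ have the same preimage in $\mathcal U$.

The product points form a Galois-stable open set. On it, $\iota_!\mathbb Q_\ell$ is universally locally acyclic over $S$. Indeed, every constructible sheaf on $Y$ is universally locally acyclic over the base field [SGA, Th. finitude 2.16].

*Step 1: a point with $t=0$ is a product point if $v_c$ is not bad.*

Replace $\overline{\mathcal X}$ by the $\mathbb G_m$-torsor $\mathcal X'$ on which $(t,c)\in\mathbb A^{d+1}\setminus0$. At the given point, let $Mv_c$ have divisor $\sum n_y[y]$. Choose a local parameter $z$ and local trivializations at each of these points $y$, with $M=z^{e_y}$ when $y\in\mathfrak m$.

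A deformation of the point over an Artinian local $\overline{\mathbb F}$-algebra $R$ consists of a lift of $(s,t,c)$ and nilpotent elements $z_{y,1},\dots,z_{y,n_y}$, such that at each $y$
$$f:=ta+Mv_c=(\text{unit})\cdot\prod_i(z-z_{y,i})\quad\text{in }R[[z]].\tag{7}$$

Let $Y$ be the affine scheme with the following coordinates: $t$, and for each $y\in\mathfrak m$ a polynomial $\alpha_y$ of degree $<e_y$ and scalars $w_{y,1},\dots,w_{y,n_y}$. Its equations are
$$\prod_i(z-w_{y,i})\equiv t\alpha_y\pmod{z^{e_y}}.$$
Let $\mathcal G$ be the affine space of tuples $(g_y)_{y\in\mathfrak m}$ of polynomials with $\deg g_y<e_y$.

We define a map to $S\times Y$ from the completion of $\mathcal X'\times\mathcal G$ at our point and $g=0$. It preserves $s$ and $t$. At $y\in\mathfrak m$, dropping the index $y$, make the substitution $\varrho(z)=z(1+g(z))$. Then $f\circ\varrho=U\prod_i(z-w_i)$, where $w_i=\varrho^{-1}(z_i)$ and $U$ is a uniquely determined unit. Set $\alpha=(a\circ\varrho)/U\bmod z^e$.

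We claim that this map is formally smooth. Take a small extension of Artinian rings, a point of the source over the quotient, and a lift $(s,t,\alpha,w)$ of its image. Write $\prod_i(z-w_i)=t\alpha+z^eB$ and $v=v_c$. To lift the point we must solve (7) at each $y\notin\mathfrak m$, and
$$a\circ\varrho=U\alpha+z^eA,\qquad(1+g)^e\,(v\circ\varrho)+tA=UB\tag{8}$$
at each $y\in\mathfrak m$. The unknowns are $c$, the polynomials $g$, the series $U$ and $A$, and the roots and units in (7) for $y\notin\mathfrak m$. It suffices to show that the linearization at the closed point is surjective.

At $y\notin\mathfrak m$, varying the unit and the roots produces every multiple of $z^{n_y-1}$. So we need only prescribe $\delta v$ modulo $z^{n_y-1}$.

At $y\in\mathfrak m$, the closed point has $t=0$, $UB=v$ and $U\alpha\equiv a\pmod{z^e}$. Write $\delta U=Uu$. After eliminating $\delta A$, the linearization of (8), with arbitrary right sides $\epsilon_1,\epsilon_2$, is
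$$za'\,\delta g-au\equiv\epsilon_1\pmod{z^e},\qquad \delta v+(ev+zv')\,\delta g-vu=\epsilon_2.$$
A power series $u$ solving both exists exactly when
$$\frac{\delta v}v+\Bigl(e+\frac{zv'}v-\frac{za'}a\Bigr)\delta g\equiv\frac{\epsilon_2}v-\frac{\epsilon_1}a\pmod{z^e\,\overline{\mathbb F}[[z]]}.$$
The bracket equals $z\phi'/\phi$. So the $\delta g$ term produces every multiple of $z^{E_y}$ modulo $z^e$, and we need only prescribe $\delta v$ modulo $z^{\operatorname{ord}_yv+E_y}$.

Altogether we must prescribe the restriction of $\delta v\in V$ to $G(v)$. This is possible because $v$ is not bad, and the claim follows.

Hence, for some $k$, the schemes $\mathcal X'\times\mathcal G$ and $S\times Y\times\mathbb A^k$ have isomorphic completed local rings over $S\times\mathbb A^1_t$. By Artin approximation [Ar, Cor. 2.6], they have a common étale neighbourhood over $S\times\mathbb A^1_t$. Taking $Y^\circ=\{t\ne0\}$ completes Step 1.

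*Step 2: the high cohomology is lisse.*

Let $Z$ be the closed set of points that are not product points. By Step 1, the image of $Z_{s_0}$ in $\mathbb P^d$ meets the hyperplane $t=0$ in dimension at most $b-1$. So $\dim Z_{s_0}\le b$. By properness, $S'=\{s:\dim Z_s\le b\}$ is an open neighbourhood of $s_0$.

Pull back to a henselian trait in $S'$. The vanishing cycle sheaf $R^i\Phi(\iota_!\mathbb Q_\ell)$ is supported on $Z$. Its support also has dimension at most $d-i$, by semiperversity [Il, Cor. 4.6]. Its cohomology therefore vanishes above degree $2\min(b,d-i)\le b+d-i$.

Thus the hypercohomology of the vanishing cycles is zero above degree $d+b$. All specialization maps of $R^k\pi_!\mathbb Q_\ell$ are therefore isomorphisms for $k>d+b+1$, and these sheaves are lisse on $S'$.

For $s\in S(\mathbb F_Q)$, put $N(s)=\sum_{c\in\mathbb F_Q^d}\lambda_j(a+Mv_c)$. By (3) and [De],
$$N(s)=\mathcal T(s)+O(Q^{(d+b+1)/2})\qquad(s\in S'(\mathbb F_Q)),\tag{9}$$
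where $\mathcal T$ is the trace function of an integer combination of lisse mixed sheaves. Here and in Steps 3 and 4, implied constants are independent of $Q$ and $s$.

*Step 3: the variance.*

The sets $a+M\mathcal P_h$ are the classes of a Hayes group [Hay] of order $\asymp Q^{n-h}$. By Weil, the $L$-function of a nontrivial character of this group is a polynomial of degree at most $n$, with inverse roots of modulus at most $\sqrt Q$. So the sum of $\lambda_j$ twisted by such a character is $O(Q^{n/2})$. By Parseval, the sum of $\lambda_j-\bar\lambda_j$ over a class has mean square $O(Q^h)$.

Let $s\in S(\mathbb F_Q)$ be uniformly random, and let $c\ne c'$. Then $(a+Mv_c,a+Mv_{c'})$ is a uniformly random pair of distinct members of a common class. The two values of $\lambda_j$ therefore have covariance $O(Q^{-h})$. Hence
$$\mathbb E_s\,|N(s)-Q^d\bar\lambda_j|^2=O(Q^d+Q^{2d-h})=O(Q^d).\tag{10}$$

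*Step 4: from mean square to pointwise.*

We use a standard consequence of [De]. Take an integer combination of lisse mixed sheaves on a smooth geometrically connected variety. If its trace function has mean square $O(Q^w)$, then it is $O(Q^{w/2})$ everywhere.

Indeed, write the combination in terms of distinct irreducible sheaves, which are pure. Let $\sum n_i\mathcal F_i$ be the part of top weight $w_0$. Up to $o(1)$, the mean square divided by $Q^{w_0}$ equals
$$\sum_{i,k} n_in_k\operatorname{Tr}\bigl(\mathrm{Frob}^r\mid(\mathcal F_i\otimes\mathcal F_k^\vee)_{\pi_1^{\rm geom}}\bigr).$$
The eigenvalues here have modulus $1$, and the eigenvalue $1$ occurs exactly when $i=k$. So the Cesàro mean over $r$ is positive, which forces $w_0\le w$.

By (9) and (10), this applies to $\mathcal T(s)-\mathcal T(s')$ on $S'\times S'$, with $w=d+b+1$. For large $Q$, (10) also provides $s'\in S'(\mathbb F_Q)$ with $N(s')=Q^d\bar\lambda_j+O(Q^{d/2})$. Therefore
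$$N(s_0)=Q^d\bar\lambda_j+O(Q^{(d+b+1)/2}).\tag{11}$$

*Step 5: return to $\mathbb F_q$.*

Let $\mathsf P$ be the permutation matrix of Frobenius on the distinct roots of $M$. The generating function of the monic polynomials over $\mathbb F_Q$ coprime to $M$ is
$$\mathcal Z(u)=\frac{\det(1-u\mathsf P^r)}{1-Qu}.$$
So $\bar\lambda_j=B_r/A_r$, where $A_r=[u^n]\mathcal Z$ and $B_r=[u^j]\mathcal Z^{-1}\cdot[u^{n-j}]\mathcal Z$.

The sequences $A_r$ and $B_r$ have lengths at most $2^n$ and $2^{4n}$. Also $A_r\ge2^{-n}Q^n$ and $B_r=O_n(Q^{1+n-j})$, which proves the bound on $\bar\lambda_j$.

By Proposition 4, the sequence $A_rN(s_0)-Q^dB_r$ has length at most $2^{11n}$. By (11) it is $O(Q^{n+(d+b+1)/2})$. Apply (2) and divide by $A_1$. ∎

## 4. Proof of Theorem 3

**Lemma 6.** *For $0\le k\le h$, the set of nonzero $v\in\mathcal P_h$ over $\overline{\mathbb F}$ with $\deg G(v)\ge k$ has dimension at most*
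$$h-(1-1/p)k+\min(\omega,n/p).$$
*For $k=h$ its dimension is also at most $(h+\omega_p)/2$.*

**Proof.** Stratify by the numbers $\operatorname{ord}_yv$ and $E_y$ for $y\in\mathfrak m$, and by the multiplicities $n_1,\dots,n_r$ of the other zeros $x_1,\dots,x_r$ of $v$. Put
$$E=\sum E_y,\quad \omega'=\#\{y:E_y>0\},\quad h'=1+\sum n_i,\quad r'=\#\{i:p\nmid n_i\}.$$
Then $\deg G(v)=h-1-r+E$.

At each point counted by $\omega'$, the degree $n$ section $Mv$ vanishes to an order divisible by $p$. Hence $\omega'\le\min(\omega,n/p)$. Such a point either has $p\mid e_y$ or is a zero of $v$, so $h'+\omega'\le h+\omega_p$.

Parametrize the stratum by the $x_i$ and the leading coefficient, and fix the $r-r'$ points with $p\mid n_i$. The map $\delta v\mapsto u=\delta v/v$ identifies the first-order variations of the remaining parameters with
$$H^0\Bigl(\mathbb P^1,\mathcal O\bigl(\textstyle\sum_{p\nmid n_i}[x_i]\bigr)\Bigr).$$
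A variation tangent to the stratum satisfies $zu'\equiv0\pmod{z^{E_y}}$ at each $y\in\mathfrak m$.

Choose $0\le E_y'\le E_y$ with sum $E'=\min(E,r'+1)$. The jets of $u$ modulo the $z^{E_y'}$ can be prescribed independently. So the number of independent conditions on $u$ is at least
$$\sum_y\bigl(E'_y-\lceil E_y'/p\rceil\bigr)\ge(1-1/p)(E'-\omega').$$
The stratum therefore has dimension at most $r+1-(1-1/p)(E'-\omega')$.

If $E\le r'+1$, this is at most $h-(1-1/p)(\deg G(v)-\omega')$. If $E\ge r'+1$, it is at most
$$h'/p+(1-1/p)\,\omega'.\tag{12}$$
Both cases give the first assertion.

If $\deg G(v)\ge h$, then $E\ge r+1$, so (12) applies. The dimension is also at most $h'$. The smaller of these two bounds is at most $(h'+\omega')/2\le(h+\omega_p)/2$. ∎

**Lemma 7.** *Proper prime powers contribute at most $n^22^nq^{(h+1)/2}$ to $\sum_{v\in\mathcal P_h}\Lambda(a+Mv)$.*

**Proof.** Let $k\ge2$ divide $n$. In the projective space of sections $ta+Mv$, the $k$-th powers form a closed set. On the hyperplane $t=0$, the condition fixes $\operatorname{div}v$ modulo $k$, leaving dimension at most $(h-1)/k$. So the whole set has dimension at most $(h+1)/2$.

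The monic $g$ with $g^k\in a+M\mathcal P_h$ thus form a variety of dimension at most $(h+1)/2$. It is defined by equations of degree at most $k$ in $n/k$ variables. By Bézout's inequality, it has at most $k^{n/k}q^{(h+1)/2}\le2^nq^{(h+1)/2}$ rational points. Now sum over $k$ and use $\Lambda\le n$. ∎

To prove Theorem 3, take $V=\mathcal P_h$. A bad vector has $\deg G(v)>h$. By Lemma 6, Proposition 5 applies with the stated $b$. By (1), the sum of $\Lambda$ over $a+M\mathcal P_h$ differs by at most $2^{13n}q^{(h+b+1)/2}$ from $q^h$ times the mean of $\Lambda$ on the monic polynomials of degree $n$ coprime to $M$.

The sum of $\Lambda$ over those polynomials lies between $q^n-n$ and $q^n$. So this main term differs from $q^{h+\deg M}/\varphi(M)$ by at most $n2^n$. Lemma 7 finishes the proof. ∎

## 5. Proof of Theorem 1

### 5.1. Choosing the interval

Define $\rho$ by $2\rho=1-1/p-\varepsilon$. The hypothesis forces $\varepsilon<\frac12$ and $0<\rho<\frac12$.

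Replace $W$ by an interval in $\{1,\dots,n-1\}$ that maximizes $\rho|W|-|I\cap W|$. The maximum is at least $\varepsilon n/2$, so $h:=|W|\ge\varepsilon n$. By maximality,
$$\text{each initial or final segment of }W\text{ of length }k\text{ contains at most }\rho k\text{ elements of }I.\tag{13}$$

Write $W=[e,e+h-1]$ and $M=T^e$, so that $\mathfrak m$ is supported on $\{0,\infty\}$. Fix the unprescribed coefficients outside $W$ arbitrarily, keeping the constant term nonzero. The remaining polynomials form a set $a+MV$, where
$$V=\operatorname{span}\{T^i:0\le i<h,\ i+e\notin I\},\qquad d=\dim V\ge(1+\varepsilon)h/2.$$
It suffices to prove
$$\sum_{v\in V}\Lambda(a+Mv)=q^d\bigl(1+O_\varepsilon(1/q)\bigr).\tag{14}$$
Indeed, for $q$ and $n$ large, Lemma 7 shows that proper prime powers contribute at most $q^{d-1}$. Summing over the coefficients we fixed then gives the theorem.

Let $U=V^\perp\subset\mathcal P_h^*$. For an effective divisor $D$ of degree $k\le h$, let $A_D\subset\mathcal P_h^*$ be the $k$-dimensional space of functionals that factor through restriction to $D$. If $D$ has multiplicity $k_\infty$ at $\infty$, an element of $A_D$ is determined by its values on the first $k-k_\infty$ and the last $k_\infty$ monomials. So (13) gives
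$$\dim(U\cap A_D)\le\rho\deg D.\tag{15}$$
Equivalently, the restriction of $V$ to $D$ has cokernel of dimension at most $\rho\deg D$.

Put $K=\lfloor h/20\rfloor$ and $N_j=\sum_{v\in V}\lambda_j(a+Mv)$. We split (1) at $j=2K$.

### 5.2. The main term

The count of fractions in this subsection follows Bourgain [Bou] and Ha [Ha]. Let $\psi$ be a nontrivial additive character, and let $\operatorname{res}$ denote the coefficient of $T^{-1}$ in the expansion at infinity.

No element of $a+MV$ is divisible by $T$. For $T\nmid g$, orthogonality gives
$$\#\{v\in V:g\mid a+Mv\}=q^{d-\deg g}\sum_{g_1\mid g}R(g_1),\qquad R(g_1)=\sum_u\psi\bigl(\operatorname{res}(ua\overline M/g_1)\bigr).$$
Here $\overline M$ is the inverse of $M$ modulo $g_1$, and $u$ runs over the reduced residues modulo $g_1$ for which $v\mapsto\operatorname{res}(uv/g_1)$ lies in $U$.

A reduced fraction $u/g_1$ with $\deg g_1=k$ is determined by the first $2k$ coefficients of its expansion. For $k\le2K$, (13) therefore gives
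$$\sum_{\deg g_1=k}|R(g_1)|\le q^{\lfloor2\rho k\rfloor}\le q^{k-\lceil\varepsilon k\rceil}.$$
Summing over the multiples $g$ of $g_1$, we get
$$-\sum_{j\le2K}jN_j=-q^d\sum_{k\le2K}q^{-k}\sum_{\substack{\deg g_1=k\\T\nmid g_1}}\mu(g_1)R(g_1)\sum_{i\le2K-k}(k+i)\gamma_i,$$
where $\sum_i\gamma_ix^i=(1-x)\prod_{P\mid Tg_1}\bigl(1-(x/q)^{\deg P}\bigr)^{-1}$.

For $g_1=1$ we have $\gamma_i=-(1-1/q)q^{1-i}$ for $i\ge1$. This term contributes $q^d(1+O(1/q))$.

In general, $\sum|\gamma_i|2^i\le6\cdot2^k$ for $q\ge4$. So the other terms contribute at most
$$q^d\sum_{k\ge1}6(k+1)2^kq^{-\lceil\varepsilon k\rceil}=O_\varepsilon(q^{d-1})$$
once $q^\varepsilon\ge16$. It remains to bound $N_j$ for $j>2K$.

### 5.3. Most translates of $V$ are good

Fix $j>2K$. We now work over $\mathbb F_Q$, and implied constants need only be independent of $Q$ and of choices made over $\mathbb F_Q$.

The *rank* of $\theta\in\mathcal P_h^*$ is the least $\deg D$ with $\theta\in A_D$. The condition $\theta\in A_D$ is linear in the binary form defining $D$, so the rank does not change under field extension. We have
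$$\#\{\theta\in U:\operatorname{rank}\theta\le k\}\ll Q^{2\rho k}.\tag{16}$$
For $2k\ge h$ this follows from $\dim U\le\rho h$. Otherwise, take $\deg D=k$ and fix the multiplicity $k_\infty$. The difference of two such functionals lies in some $A_{D'}$, where $D'$ has degree $2k-k_\infty$ and multiplicity $k_\infty$ at $\infty$. So $\theta$ is determined by its values on the first $2k-2k_\infty$ and the last $k_\infty$ monomials, and (13) applies.

Put $\hat\lambda(\theta)=Q^{-h}\sum_{v\in\mathcal P_h}\lambda_j(a+Mv)\psi(\theta(v))$. We claim that if $\theta$ has rank $k$, then
$$|\hat\lambda(\theta)|^2\ll Q^{4-(1-1/p)k}\quad(k>K),\qquad\qquad|\hat\lambda(\theta)|\ll Q^{-K}\quad(k\le K).\tag{17}$$

*Large rank.* Each level set of $\theta$ gives a set $a'+M\ker\theta$. If $v$ is bad for $\ker\theta$, then either $\deg G(v)>h$ or $\theta\in A_{G(v)}$. In both cases $\deg G(v)\ge k$. By Lemma 6 and Proposition 5, the mean of $\lambda_j$ on each level set is $\bar\lambda_j+O(Q^{2-(1-1/p)k/2})$. The main terms cancel against $\psi$.

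*Small rank.* Let $\theta\in A_D$ with $\deg D=k\le K$, and let the monic polynomial $g$ define the finite part of $D$. Write $f=a+Mv=uf_1$, where $u\mid g^\infty$ and $(f_1,g)=1$.

If $\deg u>K$, then $f$ is divisible by one of $O(1)$ polynomials coprime to $T$ with degree in $(K,2K]$. Such $f$ have density $O(Q^{-K})$.

For fixed $u$ with $\deg u\le K$, the possible $f_1$ form a union of cosets of $Mg\mathcal P_{h'}$, where $h'=h-k-\deg u\ge18K$. These cosets are coprime to $Mg$, and $\theta(v)$ is constant on each. Also
$$\lambda_j(uf_1)=\sum_{i\le K}\lambda_i(u)\lambda_{j-i}(f_1),\qquad j-i>K.$$
By Lemma 6, Proposition 5 applies to each coset with $b=h'/2+K+2$. It shows that the mean of $\lambda_{j-i}$ there is $O(Q^{-K}+Q^{3/2-4K})=O(Q^{-K})$. This proves (17).

For $w\in\mathcal P_h$, let $m(w)$ be the mean of $\lambda_j$ on $a+M(w+V)$. By Parseval, (16) and (17),
$$\mathbb E_w|m(w)|^2=\sum_{\theta\in U}|\hat\lambda(\theta)|^2\ll Q^{4-\varepsilon K}.\tag{18}$$

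### 5.4. A generic enlargement of $V$

Put $c=\lfloor\varepsilon h/200\rfloor$. For $\mathbf w=(w_1,\dots,w_c)\in\mathcal P_h^c$, let $V_{\mathbf w}=V+\langle w_1,\dots,w_c\rangle$.

**Lemma 8.** *For $\mathbf w$ in a dense open set, the bad cone of $V_{\mathbf w}$ has codimension at least $(2+\varepsilon)c-3$ in $V_{\mathbf w}$.*

**Proof.** Work over $\overline{\mathbb F}$. Consider a divisor
$$D=k_0[0]+k_\infty[\infty]+\sum_{i=1}^rk_i[x_i],$$
with the $x_i$ distinct, finite and nonzero, and $k_i\ge1$. Put $k=\deg D$ and $D^+=D+\sum[x_i]$, and assume $k+r\le h$. Set
$$\kappa=(1-1/p)(k_0+k_\infty)+\sum_{i=1}^r(k_i+1).$$

If $G(v)\ge D$, then $\operatorname{ord}_{x_i}v\ge k_i+1$ for each $i$, and $\operatorname{ord}_y(z\phi')\ge e_y+k_y$ for $y=0,\infty$. These conditions are linear in the restriction of $v$ to $D^+$. The condition at $y$ kills the coefficients of $z^l$ in $\phi$ for $e_y\le l<e_y+k_y$ with $p\nmid l$. So the conditions define a subspace $Z(D)\subset\mathcal P_h$, and by (15),
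$$\operatorname{codim}_{\mathcal P_h}Z(D)\ge\kappa-2,\qquad\operatorname{codim}_V\bigl(Z(D)\cap V\bigr)\ge\kappa-2-\rho(k+r).\tag{19}$$
Both (15) and (19) also hold for $V_{\mathbf w}$, since it contains $V$.

*Vectors with $\deg G(v)\ge h/2$.* Suppose $G(v)$ has multiplicity at least $h/6$ at $0$ or at $\infty$. Since $1-1/p-\rho\ge\frac14$, (19) gives codimension at least $h/24-2$.

Otherwise $g^2\mid v$ for some monic $g$ of degree $l=\lceil h/12\rceil$. By (15), this has codimension at least $2l(1-\rho)-l\ge\varepsilon h/12$. For large $n$, both bounds exceed $3c$.

*Bad vectors with $\deg G(v)<h/2$.* Here some nonzero $\theta\in A_{G(v)}$ kills $V_{\mathbf w}$. Take $D\le G(v)$ minimal with $\theta\in A_D$. Then
$$\theta\in U,\qquad\theta(w_1)=\dots=\theta(w_c)=0,\qquad v\in Z(D).\tag{20}$$
There are finitely many types $(k_0,k_\infty,k_1,\dots,k_r)$. Fix one. Let $\Theta$ be the variety of tuples $(x_1,\dots,x_r,\theta)$ such that $\theta\in U\cap A_D$ and $D$ is minimal for $\theta$.

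We first bound $\dim\Theta$. Let $\partial_{y,l}(v)$ be the coefficient of $z^l$ in the expansion of $v$ at $y$, with $z=T-y$ for finite $y$. Then
$$\theta=\sum_y\sum_{l<k_y}\xi_{y,l}\partial_{y,l},\qquad\xi_{y,k_y-1}\ne0.$$
Let $r_p$ be the number of $i$ with $p\mid k_i$, and fix those $x_i$. Since $\frac{d}{dx}\partial_{x,l}=(l+1)\partial_{x,l+1}$, the map from the remaining parameters to $\theta$ has injective differential. Its image lies in $A_{D'}$, where $D'=D+\sum_{p\nmid k_i}[x_i]$. By (15),
$$\dim\Theta\le r_p+\rho(k+r-r_p).$$
Now $\kappa\ge(1-1/p)k+r+r_p$ and $2\rho=1-1/p-\varepsilon$. It follows that
$$\dim\Theta\le\frac{\kappa-\varepsilon k}2,\qquad\rho(k+r)\le\frac{\kappa-\varepsilon k}2.\tag{21}$$

If $\dim\Theta<c$, then for generic $\mathbf w$ no element of $\Theta$ kills all the $w_i$. So assume $\dim\Theta\ge c$. Since $\kappa\le2k$, (21) gives $k\ge c$.

Write $v=v_0+\sum t_iw_i$, and work in the space of triples $(\mathbf w,v_0,t)\in\mathcal P_h^c\times V\times\mathbb A^c$. Fix a point of $\Theta$. The conditions $\theta(w_i)=0$ have codimension $c$.

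* If $t\ne0$, the map $\mathbf w\mapsto v$ is an affine surjection from $(\ker\theta)^c$ onto $\ker\theta$. So (20) has codimension at least $c+\kappa-3$.
* The locus where $t=0$ and (20) holds has codimension at least $2c+\kappa-2-\rho(k+r)$, by (19).

Now let the point of $\Theta$ vary, which lowers the codimension by at most $\dim\Theta$. By (21), the two loci have codimension at least $c+\dim\Theta+\varepsilon k-3$ and $2c+\varepsilon k-2$ respectively. Both numbers are at least $(2+\varepsilon)c-3$.

The same bound holds in the fibre over a generic $\mathbf w$. Since $(v_0,t)\mapsto v$ is a linear surjection onto $V_{\mathbf w}$, the lemma follows. ∎

### 5.5. Conclusion

For every $\mathbf w$ over $\mathbb F_Q$,
$$m(0)=Q^c\cdot\bigl(\text{mean of }\lambda_j\text{ on }a+MV_{\mathbf w}\bigr)-\sum_{t\in\mathbb F_Q^c\setminus0}m\Bigl(\sum_it_iw_i\Bigr).$$
For $\mathbf w$ in the open set of Lemma 8, Proposition 5 bounds the first term by $O(Q^{c+1-j}+Q^{2-\varepsilon c/2})$.

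For each $t\ne0$, the vector $\sum t_iw_i$ is uniformly distributed as $\mathbf w$ varies. By (18), the second term has mean absolute value $O(Q^{c+2-\varepsilon K/2})$.

For large $Q$, the open set contains at least half of all $\mathbf w$, so some $\mathbf w$ satisfies both bounds. For large $n$ we have $j-1\ge2c$ and $\varepsilon K/2\ge2c$. Hence
$$\sum_{v\in V(\mathbb F_Q)}\lambda_j(a+Mv)=Q^dm(0)=O(Q^{d+2-\varepsilon c/2}).$$

Proposition 4 and (2) now bring us back to $\mathbb F_q$. For $j>2K$ and $n$ large in terms of $\varepsilon$,
$$|N_j|\le2^{9n}q^{d+2-\varepsilon c/2}\le2^{9n}q^{d-\varepsilon^3n/500}.$$
If $q^{\varepsilon^3/1000}\ge2^{10}$ and $n\ge1000/\varepsilon^3$, then $\sum_{j>2K}j|N_j|\le q^{d-1}$. Together with §5.2, this proves (14), and hence Theorem 1. ∎
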